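\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EA}{EA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\id}{id}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cond}{\mathfrak{c}}

\title{Algebraic Embeddings of $\CC^d$ into $\CC^n$ of Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We show that every algebraic embedding $\CC^d \to \CC^n$ with $n \geq d+6$
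	is carried to the standard embedding by a tame automorphism of $\CC^n$, and that
	this can be done in one-parameter families. For $n \geq d+3$ we show that,
	after tame coordinate changes in the source and the target, one component of the
	embedding is a coordinate function.
\end{abstract}

\maketitle

\section{Introduction}

The embedding problem asks whether an algebraic embedding $\CC^d \to \CC^n$ can
always be made linear by an algebraic automorphism of $\CC^n$. Two positive results
are classical. The case $(d,n) = (1,2)$ is the theorem of Abhyankar, Moh \cite{AM} and
Suzuki \cite{Suz}. The case $n \geq 2d+2$ follows from the theorem of Kaliman \cite{Ka}
and Nori, Srinivas \cite{Sr}, which applies to every smooth affine variety of dimension $d$;
see also the earlier work of Craighero \cite{Cr} and Jelonek \cite{Je}.
Stampfli \cite{St} proved the analogous statement for embeddings of $\CC$ into $\SL_m$,
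$m \geq 3$. On the negative side, counterexamples of codimension one were
recently given in \cite{OAI} for all $n \geq 4$.

The proofs in \cite{Ka, Sr, St} rest on the fact that a generic projection of the
embedding is again an embedding, which fails in smaller codimension.
For arbitrary smooth affine varieties the bound $2d+2$ is in fact optimal,
by a result of Fedorov \cite{Fe}. For affine spaces it is the best general bound
that we know of in the literature; see \cite[Section~2]{WW} for a recent overview.
Topology suggests that much more is true, since piecewise linear spheres are unknotted
in every codimension $\geq 3$ \cite{Ze}. In this article we work with projections that
do have double points, and we obtain bounds on the codimension that do not depend on $d$.

\begin{maintheorem*}[see Theorem~\ref{thm.coord} and Theorem~\ref{thm.rect}]
	Let $k$ be a field of characteristic zero, let $d \geq 1$ and let
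	$f \colon \Aff^d_k \to \Aff^n_k$ be an algebraic embedding.
	\begin{enumerate}[a)]
	\item If $n \geq d+3$, then there are tame automorphisms $\alpha$ of $\Aff^n_k$ and
	$\beta$ of $\Aff^d_k$ such that the last component of $\alpha \circ f \circ \beta$ is $x_d$.
	\item If $n \geq d+6$, then there is a tame automorphism $\alpha$ of $\Aff^n_k$ such that
	$\alpha \circ f$ is the standard embedding $x \mapsto (x,0)$.
	\end{enumerate}
\end{maintheorem*}

Part a) says that an embedding of codimension at least three is the total space of a
one-parameter family of embeddings $\Aff^{d-1} \to \Aff^{n-1}$. Part b) is proved by
induction, together with its version over Dedekind domains.
In particular, in codimension at least six every polynomial family of embeddings
$f_u \colon \CC^d \to \CC^n$, $u \in \CC$, is induced by a polynomial family of automorphisms of $\CC^n$.

We do not decide whether b) holds in codimension three, four or five, and our methods
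say nothing about codimension two. Codimension six is needed only for a dimension count in
Lemma~\ref{lem.shears}. All other steps of the induction work in codimension four.

The proofs borrow several ideas. The role of cycles of double points in a) is
suggested by Zeeman's sunny collapsing \cite{Ze} and by Sternfeld's work on
superpositions of functions \cite{Ste}. The local--global argument
follows Quillen \cite{Qu} and Suslin \cite{Su77}. It was adapted to polynomial automorphisms,
at the cost of additional variables, by Berson, van den Essen and Wright \cite{BEW}.
Rescaling by a power of a uniformizer to remove denominators goes back to
\cite{As} and \cite{BEW}.

\section{\texorpdfstring{Algebraic automorphisms of $\Aff^n$}{Algebraic automorphisms of affine space}}

We begin by fixing notation. All rings contain $\QQ$, and $\Lambda$ is a domain.
For a polynomial map $f$ over $\Lambda$ we denote by $\Lambda[f]$ the algebra
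generated by its components. Thus $f \colon \Aff^d \to \Aff^n$ is an \emph{embedding over $\Lambda$}
if $\Lambda[f] = \Lambda[x_1, \ldots, x_d]$. We write $\iota$ for the standard embedding, and
we often omit the symbol $\circ$.

A \emph{shear} is an automorphism $y \mapsto y + G(y)\xi$ of $\Aff^n$, where
$\xi \in \QQ^n$ and $G \in \Lambda[y]$ satisfies $\partial_\xi G = 0$. Let $\EA_n(\Lambda)$ be the
group generated by the shears. This is the group generated by the elementary automorphisms,
so its elements are tame. The powers of rational linear forms span all polynomials. Hence
$\EA_n(\Lambda)$ is generated by the \emph{simple shears}
\[
	y \longmapsto y + r \, \ell(y)^j \xi \, , \qquad
	r \in \Lambda, \quad j \geq 0, \quad \ell \in (\QQ^n)^\ast, \quad \ell(\xi) = 0 \, .
\]
We write $f \sim g$ if $f = \alpha g$ for some $\alpha \in \EA_n(\Lambda)$, and we call $f$
\emph{rectifiable} if $f \sim \iota$.

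Suppose that $\Lambda$ is local or a polynomial ring in one variable over a field. Then
$\SL_n(\Lambda) \subseteq \EA_n(\Lambda)$, and $\GL_n(\Lambda)$ normalizes $\EA_n(\Lambda)$.
For $n > d$ it follows that linear embeddings are rectifiable, and that
rectifiability is not affected by composing with elements of $\EA_d(\Lambda)$ or
$\GL_d(\Lambda)$ in the source.

The first lemma is a nonlinear form of a lemma of Suslin \cite{Su77}. We use the
commutator trick of Smith \cite{Sm}, with an unused direction in place of a new variable.

\begin{lemma}
	\label{lem.dilation}
	Let $n \geq 5$, let $0 \neq a \in \Lambda$ and let $\gamma(\zeta) \in \EA_n(\Lambda_a[\zeta])$
	satisfy $\gamma(0) = \id$. Then $\gamma(a^N \zeta) \in \EA_n(\Lambda[\zeta])$ for all large $N$.
\end{lemma}

\begin{proof}
	For a ring $D$, let $\mathcal{F} \subseteq \EA_n(D[\zeta])$ be the group generated by the simple
	shears whose coefficient $r$ is divisible by $\zeta$. It contains every shear for which
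	$G$ is divisible by $\zeta$. We claim that
	\begin{equation}
		\label{eq.conj}
		\alpha \, \delta(\zeta^2) \, \alpha^{-1} \in \mathcal{F}
	\end{equation}
	for every $\delta \in \mathcal{F}$ and every simple shear $\alpha(y) = y + r \ell(y)^j \xi$ over $D$.

	We may assume that $\delta(\zeta^2)$ is a simple shear $y \mapsto y + \zeta r' \ell'(y)^{j'} \xi'$
	with $\zeta \mid r'$. As $n \geq 5$, there is a rational vector
	$\eta \in \ker \ell \cap \ker \ell'$ outside the span of $\xi$ and $\xi'$.
	Choose a rational linear form $\mu$ with $\mu(\eta) = 1$ and $\mu(\xi) = \mu(\xi') = 0$, and put
	\[
		\delta_1(y) = y + r' \ell'(y)^{j'} \eta \, , \qquad
		\delta_2(y) = y + \zeta \mu(y) \xi' \, .
	\]
	Then $\delta(\zeta^2) = \delta_1^{-1} \delta_2 \delta_1 \delta_2^{-1}$. The maps
	\begin{align*}
		\alpha \delta_1 \alpha^{-1}(y) &= y + r' \ell'(\alpha^{-1} y)^{j'} \eta \, , \\
		\alpha \delta_2 \alpha^{-1} \delta_2^{-1}(y) &=
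		y + r \big( \ell(y)^j - (\ell(y) - \zeta \mu(y) \ell(\xi'))^j \big) \xi
	\end{align*}
	are shears that lie in $\mathcal{F}$. This proves \eqref{eq.conj}.

	An element $\delta$ of $\EA_n(D[\zeta])$ with $\delta(0) = \id$ is a product of
	$\EA_n(D)$-conjugates of elements of $\mathcal{F}$, as one sees by splitting off the constant
	term of each coefficient. By repeated use of \eqref{eq.conj} we get
	$\delta(\zeta^m) \in \mathcal{F}$ for some $m$. Take $D = \Lambda_a[\zeta']$ and
	$\delta(\zeta) = \gamma(\zeta \zeta')$. Then $\gamma(\zeta^m \zeta')$ is a product of simple shears with
	coefficients in $\zeta \Lambda_a[\zeta, \zeta']$. It remains to substitute a large power of $a$ for $\zeta$.
\end{proof}

\begin{lemma}
	\label{lem.localglobal}
	Let $n \geq 5$ and let $f \colon \Aff^d \to \Aff^n$ be an embedding over $\Lambda$
	that is rectifiable over $\Lambda_{\mathfrak m}$ for every maximal ideal $\mathfrak m$.
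	Then $f \sim df_0$, where $df_0$ is the linear part of $f$.
\end{lemma}

\begin{proof}
	We may assume that $f(0) = 0$. Put $f_\lambda(x) = \lambda^{-1} f(\lambda x)$, so that
	$f_1 = f$ and $f_0 = df_0$. The elements $b \in \Lambda$ such that
	$f_{\lambda + b \zeta} \sim f_\lambda$ for all $\lambda, \zeta \in \Lambda$ form an ideal.
	It suffices to show that this ideal lies in no maximal ideal $\mathfrak m$.

	Write $f = \alpha \iota$ with $\alpha \in \EA_n(\Lambda_a)$ and $a \notin \mathfrak m$.
	Since $\alpha(0) = 0$, we can insert translations between the factors of $\alpha$ and
	write it as a product of shears that fix the origin. Hence
	$\alpha_\lambda(y) = \lambda^{-1} \alpha(\lambda y)$ lies in $\EA_n(\Lambda_a[\lambda])$, and
	$f_\lambda = \alpha_\lambda \iota$. Lemma~\ref{lem.dilation}, applied over $\Lambda[\lambda]$ to
	$\alpha_{\lambda + \zeta} \alpha_\lambda^{-1}$, shows that the ideal contains a power of $a$.
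\end{proof}

\section{Generic projection results}

In this section $\Lambda$ is a field or a discrete valuation ring, with maximal ideal $\mathfrak m$.
For a finite set $\theta$ of indeterminates, let $\Lambda(\theta)$ be the localization of
$\Lambda[\theta]$ at $\mathfrak m \Lambda[\theta]$. This is again a field or a discrete valuation ring.
To choose an object \emph{generically} means to take new indeterminates $\theta$ as its parameters
and to replace $\Lambda$ by $\Lambda(\theta)$. Finitely many elements of $\Lambda(\theta)$ can always be
specialized to $\Lambda$ by substituting suitable rational numbers for $\theta$.
So generic choices are allowed in proofs of rectifiability and of Theorem~\ref{thm.coord}.

For a finite polynomial map $p \colon \Aff^m \to \Aff^r$ over $\Lambda$, the \emph{conductor}
$\cond(p)$ is the largest ideal of $\Lambda[\Aff^m]$ contained in $\Lambda[p]$. A geometric
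point $z$ lies in its zero set $V(\cond(p))$ if and only if $p$ is not immersive at $z$ or
$p(z) = p(z')$ for some $z' \neq z$.

\begin{lemma}
	\label{lem.linear}
	Let $Y$ be an affine scheme of finite type over $\Lambda$ with fibres of dimension $\leq m$.
	Let $\varphi_1, \ldots, \varphi_r \colon Y \to \Aff^n$ be morphisms, let $\ell_1, \ldots, \ell_r$
	be generic linear forms and put $p = (\ell_1 \varphi_1, \ldots, \ell_r \varphi_r)$.
	\begin{enumerate}[a)]
	\item Assume that $r > m$, or that $\Lambda$ is a field and $r \geq m$. Let $y$ be a point of $Y$ over
	the fraction field of a valuation ring that is a $\Lambda$-algebra. If $p(y)$ is integral, then
	some $\varphi_i(y)$ is integral. In particular, $p$ is finite if all $\varphi_i$ are embeddings.
	\item Assume that $\Lambda$ is a field and $Y = \Aff^m$. The pairs of points that are separated
	by every $\varphi_i$ but not by $p$ form a set of dimension $\leq 2m-r$. The same bound holds for
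	the tangent directions that are killed by $dp$ but by no $d\varphi_i$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The closure of the image of $Y$ in $(\PP^n)^r$ has fibres of dimension $\leq m$. Let $Y_\infty$
	be its intersection with the product of the hyperplanes at infinity; over a field,
	$\dim Y_\infty < m$. The $r$ generic equations $\ell_i = 0$, one from each factor, have no
	common zero on $Y_\infty$. If $p(y)$ were integral and no $\varphi_i(y)$ were, then $y$ would
	specialize to such a zero. The last assertion of a) follows from the valuative criterion for properness.
	In b), each of the $r$ generic linear conditions lowers the dimension by one.
\end{proof}

\begin{lemma}
	\label{lem.poles}
	Let $O$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$.
	Let $g \colon \Aff^m \to \Aff^n$ be an embedding over $O$, and let $p \colon O^n \to O^r$ be a linear
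	surjection such that $pg$ is finite and is an embedding modulo $t$.
	Let $g'$ be a polynomial map over $O$ such that $pg' = pg$ and the components of $g'-g$ lie in $K[pg]$.
	Then $g' \sim g$.
\end{lemma}

\begin{proof}
	The finite $O[pg]$-module $M = O[\Aff^m]/O[pg]$ satisfies $M = tM$, so $t$ acts bijectively on it.
	Hence the components of $g'-g$ lie in $O[pg]$. In linear coordinates adapted to $p$,
	the map $g'$ is therefore obtained from $g$ by shears along $\ker p$.
\end{proof}

Let $d \geq 2$, let $\pi \colon \Aff^d \to \Aff^{d-2}$ be the projection to the first $d-2$ coordinates,
and let $H$ be the plane $\ker \pi$. Given a map $p$ on $\Aff^d$, a \emph{path of length $l$} is a
sequence of $2l$ distinct geometric points $a_1, b_1, \ldots, a_l, b_l$ with
\[
	p(a_i) = p(b_i) \quad (1 \leq i \leq l) \, , \qquad \pi(b_i) = \pi(a_{i+1}) \quad (1 \leq i < l) \, .
\]
It is a \emph{cycle} if in addition $\pi(b_l) = \pi(a_1)$. A set of negative dimension is empty.

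\begin{lemma}
	\label{lem.position}
	Let $f \colon \Aff^d \to \Aff^n$ be an embedding over $\Lambda$ with $d \geq 2$ and $n \geq d+3$.
	After adjoining indeterminates to $\Lambda$ and composing $f$ with elements of $\EA_n$ and $\GL_d$,
	the map $p = (f_1, \ldots, f_{n-1})$ has the following properties, where b) and c) hold over
	every algebraically closed field that is a $\Lambda$-algebra.
	\begin{enumerate}[a)]
	\item The map $p$ is finite, and $\pi$ is finite on $V(\cond(p))$.
	\item For $l \leq 2d$, the paths of length $l$ form a set of dimension at most $d-2-l(n-d-3)$, and
	the cycles of length $l$ form a set of dimension at most $-l(n-d-3)$.
	\item Let $r \geq 1$ and let $z_1(\tau), \ldots, z_r(\tau)$ be formal arcs in $\Aff^d$ with distinct origins
	and $pz_1 = \dots = pz_r$. Let $h_i(\tau)$ be formal arcs in $H$ with $h_i(0) \neq 0$, and put
	$w(\tau) = \sum_i dp_{z_i(\tau)} h_i(\tau)$. Then $w(0) \neq 0$. If $(\pi z_i)'(0) \neq 0$ for all $i$,
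	then also $w \neq (pz_1)'$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	We start with a variant of the transversality theorem \cite[Theorem~1.15]{AFKKZ}. Let $T$ be a finite
	$\QQ$-scheme with tangent spaces of dimension $\leq 2$, and let $\mathcal{J}$ be the variety of embeddings
	$T \to \Aff^n$. For $j \in \mathcal{J}$, the projection along a general rational vector $\xi$ embeds $j(T)$.
	So the velocity fields $G\xi$ of the shears over $\QQ$ span the tangent space of $\mathcal{J}$ at $j$.
	By Noetherianity there is a finite product $\psi_\theta$ of one-parameter groups of shears such that
	$\theta \mapsto \psi_\theta j$ is submersive at $\theta = 0$ for every $j$.

	Let $\varphi_\theta$ be a composition of $M > \dim \mathcal{J}$ copies of this family with independent
	parameters. The map $\theta \mapsto \varphi_\theta j$ is submersive as soon as one factor is.
	Hence it is submersive outside a set of codimension $\geq M$. Counting the dimension of the incidence variety,
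	we obtain for locally closed $\mathcal{A}, \mathcal{B} \subseteq \mathcal{J}$ and generic $\theta$
	\begin{equation}
		\label{eq.transversal}
		\dim (\varphi_\theta \mathcal{A} \cap \mathcal{B}) \leq \dim \mathcal{A} - \codim \mathcal{B} \, .
	\end{equation}
	One family $\varphi_\theta$ can be chosen for finitely many $T$ at once.

	Now compose $f$ with a generic $\varphi_\theta$, and then choose generic linear coordinates in the target
	and in the source, scaling $f_n$ so that the change in the target has determinant one.
	All parameters are independent, so each of the three choices is generic with respect to the other two.
	By Lemma~\ref{lem.linear}, $p$ is finite and the fibres of $V(\cond(p))$ over $\Spec \Lambda$
	have dimension at most $2d-n+1$. Applying Lemma~\ref{lem.linear}~a) to $V(\cond(p))$, we get a)
	provided that $\Lambda$ is a field or $n \geq d+4$. \emph{We assert and use the second half of a) only in these two cases.}

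	For b) and c) we apply \eqref{eq.transversal}. In each case $\mathcal{A}$ consists of the embeddings that
	factor through $f$ and satisfy the conditions on $\pi$ and $H$, and $\mathcal{B}$ is given by the
	conditions on $p$, which are independent linear equations.

	For b), let $T$ consist of $2l$ points. Then $\codim \mathcal{B} = l(n-1)$, while
	$\dim \mathcal{A}$ is $2ld - (l-1)(d-2)$ for paths and $2ld - l(d-2)$ for cycles.

	The same count with $d+1$ points shows that the fibres of $p$ have at most $d$ points, so $r \leq d$ in c).
	Let $T$ consist of $r$ copies of $\Spec \QQ[\varepsilon]/(\varepsilon^2)$. The data $(z_i(0), h_i(0))$ with
	$w(0) = 0$ form a set of dimension at most $r(d+2) - r(n-1) \leq 0$. This set is stable under
	scaling of the $h_i(0)$, so it is empty.

	Finally, let $T$ consist of $r$ copies of $\Spec \QQ[\tau, \varepsilon]/(\tau^N, \varepsilon^2)$, embedded
	by $z_i + \varepsilon h_i$. The data that satisfy $pz_i \equiv pz_1$ modulo $\tau^N$ and
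	$w \equiv (pz_1)'$ modulo $\tau^{N-1}$ form a set of dimension at most
	\[
		rN(d+2) - (rN-1)(n-1) \leq n-1 \, .
	\]
	One solution yields an $(N-1)$-dimensional family of solutions $(z_i \circ \chi, \ \chi' \cdot h_i \circ \chi)$,
	where $\chi$ runs through the reparametrizations. For $N = n+1$ this is impossible.
\end{proof}

\section{\texorpdfstring{Algebraic embeddings of $\Aff^d$ into $\Aff^n$ for $n \geq d+3$}
{Algebraic embeddings in codimension at least three}}

\begin{theorem}
	\label{thm.coord}
	Let $d \geq 1$ and let $f \colon \Aff^d \to \Aff^n$ be an embedding over $\Lambda$. Assume that $\Lambda$ is a field and
	$n \geq d+3$, or that $\Lambda$ is a discrete valuation ring and $n \geq d+4$. Then there are
	$\alpha \in \EA_n(\Lambda)$ and $\beta$ in the group generated by $\EA_d(\Lambda)$ and $\GL_d(\Lambda)$
	such that the last component of $\alpha f \beta$ is $x_d$.
\end{theorem}

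For $d = 1$, a generic projection of $f$ to $\Aff^{n-1}$ is an embedding by Lemma~\ref{lem.linear}, and
one shear suffices. So let $d \geq 2$, and let $f$ and $p$ be as in Lemma~\ref{lem.position}. Put
\[
	P = \Lambda[x_1, \ldots, x_d] \, , \qquad A = \Lambda[p] \, , \qquad R = \Lambda[x_1, \ldots, x_{d-2}] \, .
\]
A \emph{coordinate pair} is a pair $(v,u)$ in $P = R[x_{d-1}, x_d]$ that defines an element of $\EA_2(R)$.
We call an ideal $I \subseteq R$ \emph{solvable} if
\[
	u - f_n \in A + IP
\]
for some coordinate pair $(v,u)$. It is enough to have $u - f_n \in A + R[v] + IP$, since an element of $R[v]$ can be
subtracted from $u$. The theorem follows once we know that the zero ideal is solvable.

\begin{lemma}
	\label{lem.newton}
	If $I$ is solvable, then so is $I^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.newton}]
	Write $u - f_n \equiv \sum_j r_j (v + c_j u)^{m_j}$ modulo $A$, with $r_j \in I$ and $c_j \in \QQ$.
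	Apply the shears
	\[
		(v,u) \longmapsto (v,u) + r_j (v + c_j u)^{m_j} (c_j, -1)
	\]
	one after the other. Their effects add up modulo $I^2 P$, so the new pair shows that $I^2$ is solvable.
\end{proof}

From now on let $I \subsetneq R$ be a radical ideal. Put $S = V(I)$ and $X = \pi^{-1}(S) = S \times H$.
Let $k$ be the fraction field of $\Lambda$ if $S$ meets the generic fibre, and the residue field of $\Lambda$ otherwise.
Let $s = \dim S_k$. The generic points of the $s$-dimensional components of $S_k$ will be called \emph{top points}.
They are generic points of $S$.

Let $\mathfrak b$ be the largest ideal of $P/IP$ contained in the image of $A$, and put $B = (P/IP)/\mathfrak b$.
As $\mathfrak b$ contains the image of $\cond(p)$, the ring $B$ is finite over $A$ and over $R$.

Fix a large algebraically closed field $\Omega \supseteq k$. Let $\mathcal{C}$ be the set of points $z \in X(\Omega)$
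over top points such that $p(z') = p(z)$ for some $z' \neq z$ in $X(\Omega)$.
Such a point $z'$ also belongs to $\mathcal{C}$. Indeed, $p$ and $\pi$ are finite on $V(\cond(p))$, so $\pi(z)$ and $\pi(z')$
have the same transcendence degree over $k$. We regard $\mathcal{C}$ as the set of edges of a bipartite
graph $\mathcal{G}$, in which the edge $z$ joins the vertices $\pi(z)$ and $p(z)$.

\begin{lemma}
	\label{lem.reduced}
	Over the top points, $\Spec B$ is reduced and its set of $\Omega$-points is $\mathcal{C}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.reduced}]
	The formation of $\mathfrak b$ commutes with flat base change. So we may work over $\bar k$ and
	complete at points of $\Aff^{n-1}$. Let $C$ be the image under $p$ of an $s$-dimensional component of
	$X \cap V(\cond(p))$. Let $y$ be a general closed point of $C$, with preimages $z_1, \ldots, z_r$ in $X$.
	At each $z_i$, the reduced preimage of $C$ in $X$ is smooth, and it is \'etale over $C$ and over $S$.
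	On the formal neighbourhood $\hat C$ of $y$ in $C$ we thus have sections $z_i(\cdot)$ of $p$, and
	$(a,h) \mapsto z_i(a) + h$ identifies $\hat C \times \hat H$ with the formal neighbourhood of $z_i$ in $X$.

	We claim that the map
	\[
		T_y C \oplus H^r \longrightarrow \bar k^{n-1} \, , \quad (w, h_1, \ldots, h_r) \longmapsto w - \sum_i dp_{z_i} h_i
	\]
	is injective. Otherwise, as $y$ is general, there is a non-trivial relation $w = \sum dp(h_i)$ between vector fields
	along $\hat C$, each of which is either identically zero or non-zero at $y$. Discard the indices with $h_i = 0$.
	The case $w = 0$ contradicts the first assertion of Lemma~\ref{lem.position}~c).
	If $w \neq 0$, then a formal integral curve of $w$ contradicts the second assertion.

	By the claim, $(a, h_1, \ldots, h_r) \mapsto a + \sum_i (p(z_i(a) + h_i) - a)$ is a closed embedding of
	$\hat C \times \hat H^r$. Hence the completed image of $A$ consists of the $r$-tuples of functions on
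	$\hat C \times \hat H$ that agree on $\hat C \times \{0\}$. So $\mathfrak b$ is the unit ideal if $r = 1$, and
	it is the ideal of the $r$ copies of $\hat C \times \{0\}$ if $r \geq 2$.
\end{proof}

The next two lemmas are needed only for $n = d+3$, and in them $\Lambda = k$ is a field.
Call $b \in R$ \emph{admissible} if it vanishes at no top point. Let $Q$ be the localization of $B$ at the admissible
elements. By Lemma~\ref{lem.reduced} it is a product of fields, and its elements are functions on $\mathcal{C}$.
Let $B'$ be the image of $B$ in $Q$. For $\rho \in \{\pi, p\}$ and $z, z' \in \mathcal{C}$, we write $z' \sim_\rho z$ if
$z' \neq z$ and $\rho(z') = \rho(z)$. Let $D_\pi$ and $D_p$ be the images of $R$ and $A$ in $B$.

\begin{lemma}
	\label{lem.trace}
	There is $c \in B$, invertible in $Q$, with the following properties.
	\begin{enumerate}[a)]
	\item For $e \in B$ and $\rho \in \{\pi, p\}$ there is $e^\rho \in B$ such that
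	\[
		e^\rho B \subseteq D_\rho + eB \qquad \text{and} \qquad e^\rho(z) = c(z) \prod_{z' \sim_\rho z} e(z') \, .
	\]
	\item For $v \in B$ there is $e_0 \in B$ such that
	\[
		e_0 B \subseteq D_\pi[v] \qquad \text{and} \qquad e_0(z) = c(z) \prod_{z' \sim_\pi z} (v(z) - v(z')) \, .
	\]
	\end{enumerate}
	The same $c$ works after adjoining indeterminates to $k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.trace}]
	Let $D'$ be the image of $D_\rho$ in $B'$, and let $\tilde D \subseteq \tilde B$ be the normalizations of $D'$ and $B'$.
	The ring $Q$ is finite \'etale over the total ring of fractions of $D'$, and the trace $\Tr$ is the sum over the
	fibres of $\rho$ in $\mathcal{C}$. The function $e^\sharp(z) = \prod_{z' \sim_\rho z} e(z')$ lies in $\tilde B$.
	Let $g \in B'$. All terms of $\Tr(e^\sharp g)(z)$ other than $e^\sharp(z) g(z)$ contain the factor $e(z)$. Hence
	\[
		e^\sharp g \in \tilde D + e \tilde B \, .
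	\]
	For $\rho = \pi$, consider the polynomial $\sum_{z'} g(z') \prod_{z'' \sim_\pi z'} (Y - v(z''))$ in a variable $Y$, where $z'$ runs
	through the fibre of $z$. It has coefficients in $\tilde D$. Substituting $Y = v(z)$ shows that the function
	$g(z) \prod_{z' \sim_\pi z} (v(z) - v(z'))$ lies in $\tilde D[v]$.

	The finite $D_\rho$-modules $\tilde B/B'$, $\tilde D/D'$ and $\ker(B \to B')$ have dimension $< s$. So they are killed
	by an element $c_\rho \in D_\rho$ that is invertible in $Q$. Multiplication by $c_\rho$ turns the
	relations above into relations in $B'$, and a second multiplication lifts them to $B$.
	Thus $c = c_\pi^2 c_p^2$ has the required properties.
\end{proof}

The point of the following lemma is that $b$ does not depend on the coordinate pair. We use Huneke's uniform
Brian\c{c}on--Skoda theorem \cite[Theorem~4.13]{Hu} in the following form. For a reduced algebra of finite type
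over a field there is an integer $N$ such that $b^N \in J$ whenever an element $b$ is integral over an ideal $J$.

\begin{lemma}
	\label{lem.uniform}
	There is an admissible $b \in R$ with the following property. Let $(v_0, u)$ be any coordinate pair, let
	$G \in R \otimes k(\theta)$ be the generic polynomial of degree $\leq s$, and put $v = v_0 + Gu$. Then, over $k(\theta)$,
	\[
		bP \subseteq A + R[v] + IP \, .
	\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.uniform}]
	Take $e_0$ from Lemma~\ref{lem.trace}~b) and put $e_{j+1} = (e_j^p)^\pi$. Then the ideal
	$J = (e_0, \ldots, e_s)$ is contained in $D_p + D_\pi[v]$. It suffices to find an admissible $b$, independent of $(v_0,u)$,
	that is integral over the image of $J$ in $B' \otimes k(\theta)$. Indeed, Huneke's theorem then puts a fixed power of $b$
	into this image, and $\ker(B \to B')$ is killed by an admissible element. By construction,
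	\begin{equation}
		\label{eq.walks}
		e_j(z) = c_j(z) \prod \big( v(z_j) - v(z_j') \big) \, ,
	\end{equation}
	where $c_j \in \tilde B$ is invertible in $Q$ and independent of $v$, and the product is over all walks
	\[
		z = z_0 \sim_\pi z_0' \sim_p z_1 \sim_\pi z_1' \sim_p \dots \sim_p z_j \sim_\pi z_j' \, .
	\]

	We check integral dependence by valuations. For each of the finitely many components of $\Spec B'$, fix a point
	$z \in \mathcal{C}$ of it that is generic over $k(\theta)$. Let $L$ be the algebraic closure of $k(z)$.
	Let $\nu$ be a valuation of $L(\theta)$ that is trivial on $k(\theta)$ and non-negative on the coordinates of $z$.
	All points of the walks in \eqref{eq.walks} have coordinates in $L$ that are integral over $k[z]$.
	Call a value \emph{bounded} if it is at most $\nu(b(z))$ for an admissible $b$ that depends neither on $\nu$ nor on $(v_0,u)$.
	A fixed non-zero element of $L$ that is integral over $k[z]$ has bounded value.
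	We have to show that $\min_j \nu(e_j(z))$ is bounded.

	This is clear if one of the products \eqref{eq.walks} is empty. Otherwise choose, for each $j = 0, \ldots, s$, a walk whose
	factor has the largest value. Let $a_j, a_j'$ be its last two points. Put $y_j = \pi(a_j) = \pi(a_j')$ and
	$\Delta_j g = g(a_j) - g(a_j')$. There are only finitely many walks, so it is enough to bound $\min_j \nu(\Delta_j v)$.

	The points $y_0, \ldots, y_s$ are distinct. For they are the ends of non-backtracking walks of different lengths in $\mathcal{G}$
	that start at $\pi(z)$. If two of them agreed, then $s \geq 1$ and $\mathcal{C}$ would contain a cycle of length at most $2s$.
	By Lemma~\ref{lem.position}~b) the points of such a cycle are algebraic over $k$, whereas the points of $\mathcal{C}$ have
	transcendence degree $s$.

	Since $(v_0,u)$ is an automorphism over $R$, we have
	\[
		\min \big( \nu(\Delta_j v_0), \nu(\Delta_j u) \big) = \min \big( \nu(\Delta_j x_{d-1}), \nu(\Delta_j x_d) \big) \, ,
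	\]
	and this value is bounded. Moreover $\Delta_j v = \Delta_j v_0 + G(y_j) \Delta_j u$. So we are done if
	$\nu(\Delta_j u) > \nu(\Delta_j v_0)$ for some $j$, and we may assume that all $\nu(\Delta_j u)$ are bounded.

	Write $G = \sum \theta_i m_i$, where the $m_i$ are the monomials of degree $\leq s$. Then
	\[
		(\Delta_j v)_j = (\Delta_j v_0)_j + \sum_i \theta_i w_i \, , \qquad w_i = (m_i(y_j) \Delta_j u)_j \in L^{s+1} \, .
	\]
	Let $L^\circ$ be the valuation ring of $\nu$ in $L$, and let $E$ be the $L^\circ$-module spanned by the $w_i$.
	By Lagrange interpolation at the points $y_j$, it contains $\delta \cdot (L^\circ)^{s+1}$ for an element
	$\delta \neq 0$ of bounded value. In particular, $E$ is free of rank $s+1$.

	Suppose that $\nu(\Delta_j v) > \nu(\delta)$ for all $j$. Then the coordinates of $(\Delta_j v)_j$ in a basis of $E$
	all have positive value. So the residues of the $\theta_i$ satisfy $s+1$ independent affine-linear equations over the
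	residue field of $L^\circ$. That field has transcendence degree at most $s$ over $k$, while the residues of the $\theta_i$ are
	algebraically independent over $k$. This is a contradiction, and hence $\min_j \nu(\Delta_j v) \leq \nu(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.coord}]
	Suppose that the zero ideal is not solvable, and let $I$ be maximal among the ideals that are not solvable.
	Then $I \neq R$, and $I$ is radical by Lemma~\ref{lem.newton}. We use the notation introduced above.

	Assume first that $n \geq d+4$. By Lemma~\ref{lem.position}~b) there is no path of length $d-1$ and no cycle of
	length at most $d-1$. So $\mathcal{G}$ is empty or has a vertex of degree one. The vertices $p(z)$ have degree at least two.
	By Lemma~\ref{lem.reduced} there is therefore a top point $\eta$ over which $B$ has dimension at most one as a vector space
	over the residue field of $\eta$. Hence there is $b \in R$, not vanishing at $\eta$, such that $bB$ lies in the image of $R$.
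	This means that $bP \subseteq A + R + IP$. The ideal $I + bR$ is solvable by the maximality of $I$. Hence $I$ is solvable, a contradiction.

	Assume now that $\Lambda = k$ is a field and $n = d+3$. Take $b$ from Lemma~\ref{lem.uniform}. Again $I + bR$ is solvable,
	say by the pair $(v_0,u)$. With $v = v_0 + Gu$ we get $u - f_n \in A + R[v] + IP$ over $k(\theta)$.
	Specializing $\theta$, we find that $I$ is solvable. This contradiction completes the proof.
\end{proof}

\section{\texorpdfstring{Algebraic embeddings of $\Aff^d$ into $\Aff^n$ for $n \geq d+6$}
{Algebraic embeddings in codimension at least six}}

\begin{theorem}
	\label{thm.rect}
	Let $\Lambda$ be a field or a Dedekind domain containing $\QQ$, and let $f \colon \Aff^d \to \Aff^n$ be an embedding over
	$\Lambda$ with $n \geq d+6$. Then $f \sim df_0$. In particular, $f$ is rectifiable if $\Lambda$ is a field,
	a discrete valuation ring, or a polynomial ring in one variable over a field.
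\end{theorem}

The main case is that of a discrete valuation ring $O$. We denote its uniformizer by $t$, its residue field by $\kappa$ and its
fraction field by $K$. Let $u$ and $w$ be two of the coordinates of $\Aff^m$. An embedding
$W \colon \Aff^m \to \Aff^n$ over $O$ will be called a \emph{ribbon} if
\begin{enumerate}[i)]
	\item $W$ is rectifiable over $K$, and
	\item $W \equiv W_0$ modulo $tu$ for a linear embedding $W_0$ over $O$.
\end{enumerate}
We realize the given embedding as the section $w = 0$ of a ribbon. Then we move this section inside the ribbon until it meets
the double points of the relevant projections only where $u = 0$.

We use two theorems on polynomial rings. Finitely generated projective modules over a polynomial ring over $O$ are free
\cite{Qu, Su76}. For $c \geq 3$, the group $\SL_c$ of a polynomial ring over a field is generated by elementary matrices \cite{Su77}.

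\begin{prop}
	\label{prop.ribbon}
	Let $d \geq 1$ and $n \geq d+4$. Let $F \colon \Aff^{d-1} \to \Aff^{n-1}$ be an embedding over $O[u]$ that is rectifiable over $K[u]$
	and satisfies $F \equiv \iota$ modulo $tu$. After adjoining indeterminates to $O$, there is a ribbon
	$W \colon \Aff^{d+1} \to \Aff^n$ such that $W|_{w=0} \sim (F,u)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop.ribbon}]
	Put $c = n-d$ and write the points of $\Aff^{n-1}$ as $(x,y) \in \Aff^{d-1} \times \Aff^c$. The indices
	$d, \ldots, n-1$ of the $y$-coordinates will be called \emph{normal}. Let $\mathcal{P}$ be the group of block matrices
	$\left(\begin{smallmatrix} 1 & \ast \\ 0 & M \end{smallmatrix}\right)$ with $M \in \SL_c$. Over a polynomial ring over a field,
	$\mathcal{P}$ is generated by the elementary matrices $E_{ij}(a)$ with $j$ normal.

	\emph{Step 1: the derivative along the embedding.}
	The Jacobian matrix $dF$ with respect to $x$ has a left inverse, so its cokernel is free. Hence $dF$ forms the first $d-1$ columns
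	of a matrix $J \in \SL_{n-1}(O[x,u])$. Modulo $t$, the matrix $J$ lies in $\mathcal{P}(\kappa[x,u])$, and this group lifts to
	$\mathcal{P}(O[x,u])$. So we may assume that $J \equiv 1$ modulo $t$. After replacing $J$ by $J \cdot (J|_{u=0})^{-1}$
	we have $J \equiv 1$ modulo $tu$.

	Every element of $\mathcal{P}(K[x,u])$ is the derivative along $\iota$ of some $h \in \EA_{n-1}(K[u])$ with $h\iota = \iota$.
	For $E_{ij}(a)$ with $i$ normal, take the shear that adds $a(x) y_j$ to $y_i$. The other generators are commutators of
	these with constant matrices. So we can write $F = \alpha\iota$ with $\alpha \in \EA_{n-1}(K[u])$ and $d\alpha \circ \iota = J$.
	After replacing $\alpha$ by $\alpha \circ (\alpha|_{u=0})^{-1}$ we have in addition $\alpha|_{u=0} = \id$.
	Choose $N \geq 1$ such that $t^{N-1}\alpha$ has coefficients in $O[u]$.

	\emph{Step 2: approximation.}
	There is $\gamma \in \EA_{n-1}(O[u])$ such that
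	\[
		\gamma \equiv \id \pmod{tu} \qquad \text{and} \qquad \gamma F \equiv \iota \pmod{t^{N+1}} \, .
	\]
	Indeed, suppose we have reached $\gamma F = \iota + t^j u \Theta(x,u)$ with $j \geq 1$. For $i < d$, conjugate the shear
	$x_i \mapsto x_i - t^j u y_{n-1}$ by the shear $y_{n-1} \mapsto y_{n-1} + \Theta_i(x,u)$. The result is the identity modulo $t^j u$.
	Modulo $t^{j+1}u$, it removes the error in the component $x_i$ and affects no other $x$-component. Afterwards the errors in the
	normal components are removed modulo $t^{j+1}u$ by subtracting functions of $x$ and $u$ that are divisible by $t^j u$.

	\emph{Step 3: rescaling.}
	Let $\sigma(x,y) = (x, t^N y)$. By Taylor's formula and Step~1,
	\[
		\alpha\sigma(x,y) \equiv F(x) + t^N (0,y) \pmod{t^{N+1}} \, .
	\]
	Hence $\gamma\alpha\sigma \equiv \sigma$ modulo $t^{N+1}$. So $\beta = \sigma^{-1}\gamma\alpha\sigma$ has coefficients in $O[u]$,
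	and $\beta \equiv \id$ modulo $tu$. It is invertible over $K[u]$ and has Jacobian determinant one. By the formal inverse function theorem
	it is invertible over $O[u]$. Thus
	\[
		U(x,w,u) = \big( \beta(x,w,0,\ldots,0), u \big)
	\]
	is an embedding $\Aff^{d+1} \to \Aff^n$ over $O$. Modulo $tu$ it agrees with $U_0 = (x,w,0,\ldots,0,u)$.
	Extend $\sigma$ by the identity on $u$. Then $\sigma U$ is rectifiable over $K$, and $\sigma U|_{w=0} = (\gamma F, u)$.
	However, $\sigma U$ is not an embedding over $O$.

	\emph{Step 4: correction by transvections.}
	We construct matrices $S_{d-1} = \sigma, S_d, \ldots, S_{n-1}$ over $O$ with the same determinant, such that
	\[
		S_j U = S_{j-1} U + U_j \xi_j
	\]
	for vectors $\xi_j \in O^n$. Given $S_{j-1}$, let $\mu$ be the $j$-th row of $S_{j-1}^{-1}$, and let $\mu'$ be a primitive
	multiple of $\mu$ over $O$. Put $p = (\mu', \ell_1, \ldots, \ell_{n-2})$ with generic linear forms $\ell_i$. This is a surjection
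	$O^n \to O^{n-1}$. Let $\xi_j$ generate its kernel, and put $S_j = (1 + \xi_j \mu) S_{j-1}$.

	Since $n-2 > d+1$, Lemma~\ref{lem.linear}~a) shows that $O[S_{j-1}U]$ is finite over $O[pS_{j-1}U] = O[pS_jU]$.
	So the components of $S_{j-1}U$, and therefore also $U_j$, are integral over $O[S_jU]$.

	Put $g_j = S_jU|_{w=0}$. All $g_j$ are congruent to $(x,0,u)$ modulo $t$, so $pg_{j-1}$ is an embedding modulo $t$.
	If $g_{j-1}$ is an embedding, then $pg_{j-1}$ is finite by the previous paragraph. Moreover,
	$g_j - g_{j-1} = \mu(g_{j-1})\xi_j$ has components in $K[pg_{j-1}]$. By Lemma~\ref{lem.poles} and induction we get $g_j \sim g_{j-1}$ for all $j$.

	Let $W = S_{n-1}U$ and $W_0 = S_{n-1}U_0$. Then $W|_{w=0} \sim (F,u)$, the map $W$ is rectifiable over $K$, and $W \equiv W_0$ modulo $tu$.
	Modulo $t$ we have $W_0 = (x,0,u) + w\xi_d$. This is injective, because the map $p$ used for $j = d$ kills $\xi_d$ and is injective on the
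	vectors $(x,0,u)$. Finally, all components of $U$ are integral over $O[W]$. So $W$ is finite and is an embedding on both fibres.
	Hence it is an embedding over $O$.
\end{proof}

\begin{prop}
	\label{prop.section}
	Let $W \colon \Aff^m \to \Aff^n$ be a ribbon with $n \geq m+5$. Then $W|_{w=0}$ is rectifiable over $O$.
\end{prop}

For the proof, let $q \colon \Aff^m \to \Aff^{m-1}$ be a generic linear map and let $\eta \in O^m$ generate its kernel.
For $h \in O[q]$ we consider the automorphism $\tau_h(z) = z + h(z)\eta$ of $\Aff^m$.

\begin{lemma}
	\label{lem.shears}
	Let $W$ be as in Proposition~\ref{prop.section}. After adjoining further indeterminates to $O$, there is an integer $N$ such that
	$W\tau_h \sim W$ for all $h \in t^N O[q]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.shears}]
	The automorphisms $\tau$ of $\Aff^m$ with $W\tau \sim W$ form a group $\Gamma$. We first find a non-zero $g \in tO[q]$ such that
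	\begin{equation}
		\label{eq.ideal}
		\tau_h \in \Gamma \qquad \text{for all } h \in gO[q] \, .
	\end{equation}

	Choose a generic basis $\ell_1, \ldots, \ell_n$ of linear forms, and note that $n \geq 7$. On $Y = \Aff^m \times \Aff^1$ put
	$\varphi(z,\varepsilon) = W(z)$ and $\varphi'(z,\varepsilon) = W(z + \varepsilon\eta)$. For $4 \leq i \leq n-3$ let
	\[
		p_i = (\ell_1\varphi', \ldots, \ell_{i-1}\varphi', \ell_{i+1}\varphi, \ldots, \ell_n\varphi) \colon Y \longrightarrow \Aff^{n-1} \, .
	\]
	Each of $\varphi$ and $\varphi'$ occurs here at least three times. By Lemma~\ref{lem.linear}~a), if $p_i(z,\varepsilon)$ is integral for some
	valuation, then $z$ or $z + \varepsilon\eta$ is integral. This has two consequences. First, $p_i$ is finite over $O$ on the graph
	$\varepsilon = h(z)$ of every $h \in O[q]$, because $\tau_h$ is an automorphism over $O$. Second, $p_i$ is finite on all of $Y$ over $K$.
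	Indeed, since $\eta$ and $\ell_j$ are generic, the leading coefficient of $\ell_j W(z \pm \varepsilon\eta)$ as a polynomial in
	$\varepsilon$ lies in $K^\ast$.

	We claim that, over $K$, the image of $V(\cond(p_i))$ under $(z,\varepsilon) \mapsto q(z)$ has dimension at most $m-2$.
	There are two kinds of double points.
	\begin{itemize}
	\item The pairs that are separated by both $\varphi$ and $\varphi'$, but not by $p_i$, form a set of dimension at most
	$2(m+1) - (n-1) \leq m-2$, by Lemma~\ref{lem.linear}~b). The same holds for tangent directions.
	\item A pair that is identified by $p_i$ and by one of $\varphi$, $\varphi'$ gives two distinct points on the corresponding fibre of $q$
	at which three of the functions $\ell_j W$ agree. Such pairs of points form a set of dimension at most $(m+1) - 3$.
	Likewise, a tangent direction killed by $dp_i$ and by $d\varphi$ or $d\varphi'$ gives a point of this fibre at which three of the functions
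	$\ell_j \partial_\eta W$ vanish. Such points form a set of dimension at most $m-3$.
	\end{itemize}
	This proves the claim. By Lemma~\ref{lem.linear}, the maps
	\[
		p^- = (\ell_4 W, \ldots, \ell_n W) \qquad \text{and} \qquad p^+ = (\ell_1 W, \ldots, \ell_{n-3} W)
	\]
	are finite over $O$, and over $K$ the zero sets of their conductors have dimension at most $2m - (n-3) \leq m-2$.
	Hence there is a non-zero $g \in tO[q]$ that lies, over $K$, in the conductors of $p^-$, of $p^+$ and of all $p_i$.

	Let $h \in gO[q]$ and put
	\[
		W^{(i)} = (\ell_1 W\tau_h, \ldots, \ell_i W\tau_h, \ell_{i+1}W, \ldots, \ell_n W) \, .
	\]
	We apply Lemma~\ref{lem.poles} to each step of the sequence
	\[
		W^{(0)}, \ W^{(3)}, \ W^{(4)}, \ \ldots, \ W^{(n-3)}, \ W^{(n)} \, .
	\]
	The unchanged components form the map $p^-$ in the first step, the map $p^+\tau_h$ in the last step, and the restriction of some $p_i$ to the graph of $h$
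	in the others. These maps are finite. Modulo $t$ they are generic projections of $W_0$, hence embeddings.
	The changes are restrictions of functions $\ell_j\varphi' - \ell_j\varphi = \varepsilon \delta_j(z,\varepsilon)$ to the graph.
	There they agree with $h\delta_j$, which is a multiple of $g$. So they are polynomials over $K$ in the unchanged components; in the last step we use that $g\tau_h = g$.
	Thus $W^{(0)} \sim W^{(n)}$, which proves \eqref{eq.ideal}.

	Now write $W = \alpha\iota$ with $\alpha \in \EA_n(K)$. Apply Lemma~\ref{lem.dilation} to the conjugates by $\alpha$ of the translations along
	the first $m$ coordinate axes. It shows that, for some $M$, the group $\Gamma$ contains the translations $T_b$ for all $b \in t^M\ZZ^m$.
	We have $T_b^{-1}\tau_h T_b = \tau_{h \circ T_b}$ and $\tau_h\tau_{h'} = \tau_{h+h'}$. So $\tau_h \in \Gamma$ for all $h$ in the ideal
	of $O[q]$ generated by the translates $g \circ T_b$. As $t^M\ZZ^m$ is Zariski dense over $K$, these translates have no common zero over $\bar K$.
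	Therefore the ideal contains a power of $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.section}]
	Choose a generic basis $\ell_1, \ldots, \ell_n$ of linear forms, independently of $q$, and put
	\[
		p_i = (\ell_1 W_0, \ldots, \ell_{i-1}W_0, \ell_{i+1}W, \ldots, \ell_n W) \qquad (1 \leq i \leq n) \, .
	\]
	These maps are finite by Lemma~\ref{lem.linear}, and they are embeddings modulo $t$. Let $\cond$ be the intersection of their conductors.
	Then $V(\cond)$ has empty special fibre, and its generic fibre has dimension at most $2m - (n-1) \leq m-2$.
	By Lemma~\ref{lem.linear}~a), the ring $O[\Aff^m]/\cond$ is finite over $O[q]$. Since $t$ is invertible in it, $t$ is also invertible modulo $\cond \cap O[q]$.
	With $N$ as in Lemma~\ref{lem.shears}, we can therefore choose
	\[
		e \in \cond \cap O[q] \qquad \text{with} \qquad e \equiv 1 \pmod{t^N} \, .
	\]

	As $q$ is generic, $(q,u)$ is a linear coordinate system on $\Aff^m$, and the hyperplane $w = 0$ is the graph $u = \lambda$ of a linear form $\lambda \in O[q]$.
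	For $h \in O[q]$ let $j_h \colon \Aff^{m-1} \to \Aff^m$ be the section of $q$ with image $\{ u = h \}$.
	Normalize $\eta$ by $u(\eta) = 1$, so that $\tau_{h'} j_h = j_{h+h'}$. Lemma~\ref{lem.shears} gives
	\[
		Wj_\lambda \sim W\tau_{(e-1)\lambda} \, j_\lambda = Wj_{e\lambda} \, .
	\]

	Write $\ell_i W - \ell_i W_0 = u\delta_i$ with $\delta_i \in O[\Aff^m]$. On the image of $j_{e\lambda}$ this function agrees with $e\lambda\delta_i$,
	which lies in $\cond \subseteq O[p_i]$. So for $i = 1, \ldots, n$ in turn, a shear replaces the component $\ell_i Wj_{e\lambda}$ by $\ell_i W_0 j_{e\lambda}$. Hence
	\[
		Wj_{e\lambda} \sim W_0 j_{e\lambda} = W_0 \tau_{e\lambda} j_0 \sim W_0 j_0 \, ,
	\]
	where the last relation holds because $W_0$ and $W_0\tau_{e\lambda}$ are both rectifiable. The embedding $W_0 j_0$ is linear, so $Wj_\lambda$ is rectifiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rect}]
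	We argue by induction on $d$, for all $\Lambda$ at once. For $d = 0$ a translation suffices. Let $d \geq 1$.
	By Lemma~\ref{lem.localglobal} it is enough to show that $f$ is rectifiable when $\Lambda$ is a field or a discrete valuation ring.
	By Theorem~\ref{thm.coord} we may then assume that $f = (F,u)$, where $u = x_d$ and $F \colon \Aff^{d-1} \to \Aff^{n-1}$ is an embedding over $\Lambda[u]$.

	If $\Lambda$ is a field, then $F$ is rectifiable over $\Lambda[u]$ by induction. Hence $f$ is rectifiable.

	Let $\Lambda = O$ be a discrete valuation ring. We use the induction hypothesis three times.
	First, $F$ is rectifiable over $\kappa[u]$. Shears lift to $O[u]$, so we may assume that $F \equiv \iota$ modulo $t$.
	Second, there is $\beta \in \EA_{n-1}(O)$ with $\beta F|_{u=0} = \iota$. Then $\beta\iota \equiv \iota$ modulo $t$, and after replacing $F$ by $\beta F$ we have
	$F \equiv \iota$ modulo $tu$. Third, $F$ is rectifiable over $K[u]$.

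	By Proposition~\ref{prop.ribbon} there is now a ribbon $W \colon \Aff^{d+1} \to \Aff^n$ with $W|_{w=0} \sim f$.
	Since $n \geq (d+1) + 5$, Proposition~\ref{prop.section} shows that $f$ is rectifiable.
\end{proof}

\end{document}
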